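\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\T{\mathbb T}\def\D{\mathbb D}\def\H{\mathbb H}
\def\P{\mathbb P}\def\E{\mathbb E}\def\cK{\mathcal K}\def\cA{\mathcal A}
\def\L{\Lambda}\def\O{\Omega}\def\ve{\varepsilon}\def\bu{\bullet}\def\ol{\overline}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\sign{\operatorname{sign}}\def\ind{\operatorname{ind}}
\def\const{\mathrm{const}}\def\supp{\operatorname{supp}}
\def\sps{($\spadesuit$)}

\begin{document}

\title[Self-duality implies conformal invariance]
{Self-duality implies conformal invariance\\ for the Ising model on planar graphs}
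\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider ferromagnetic Ising models on arbitrary finite planar graphs, with arbitrary
couplings and no geometry given in advance. Suppose that the boundary two-point function has a
continuous scaling limit, infinite on the diagonal, and that the Kramers--Wannier dual model
has the same limit. We prove that this forces conformal invariance. The limit is a Cauchy
kernel, and the graphs can be drawn in the disc so that, in all interior simply connected
domains, FK crossing probabilities converge to the Chelkak--Smirnov formula and the driving
processes of interfaces converge to that of SLE$(16/3)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Kramers and Wannier \cite{KW} located the critical point of the square lattice Ising model by
asking when the model coincides with its dual. At that point the scaling limit has a much
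larger symmetry, the conformal one. This paper shows that on arbitrary planar graphs the first
symmetry forces the second.

The known proofs of conformal invariance start from geometry. Smirnov \cite{Sm} treated the
square lattice. Chelkak and Smirnov developed discrete complex analysis on isoradial graphs
\cite{CS11} in order to prove universality, and did so in \cite{CS12}; see \cite{CDHKS} for
the interfaces. The s-embeddings of Chelkak \cite{Ch} extend this framework to general
weighted graphs, representing them as surfaces $(S,Q)$ in Minkowski space. He proved
convergence when the tiles have bounded geometry and $Q$ is of the order of the mesh, which
covers all critical doubly periodic models. Park \cite{Pa} replaced flatness by closeness to a
maximal surface. Crossing estimates on s-embeddings are known under regularity assumptions
\cite{Ma,CW}, and convergence for weak random perturbations of the lattice model is the
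subject of \cite{OAI}. These results require a suitable embedding, or closeness to a regular
lattice. They do not say which property of the \emph{correlations} on an abstract graph makes
a conformal structure appear.

We show that asymptotic self-duality of a single observable, the boundary two-point function,
is such a property. Nothing is assumed about degrees, couplings, lattice symmetries, crossing
probabilities or critical exponents. The conformal structure and the boundary exponent
$\frac12$ are part of the conclusion.

The closest earlier result is algebraic. Galashin and Pylyavskyy \cite{GP} identified the
duality with a cyclic shift on the positive orthogonal Grassmannian. This shift has a unique
fixed point, which Galashin \cite{Ga} computed. A fixed point is exactly invariant under all
rotations of the boundary, because the square of the shift is the elementary rotation.
Asymptotic self-duality gives no such invariance, and our proof uses a different mechanism.

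\subsection{Preliminary definitions}
By a \emph{quadrangulation} $\L$ we mean a finite bipartite graph without multiple edges,
drawn in the closed unit disc, such that the circle $\T$ is a cycle of $\L$ and all inner
faces (\emph{quads}) have four sides. The edges $c$ of $\L$ are called \emph{corners}, and
$c^\bu$, $c^\circ$ denote their black and white endpoints. The black and the white diagonals
of the quads form graphs $G^\bu$ and $G^\circ$, dual to each other.

Each quad $z$ carries an arbitrary parameter $\theta_z\in(0,\frac\pi2)$. Consider the Ising
models on $G^\bu$ and $G^\circ$, both with free boundary conditions, with couplings
\[
\tanh J^\bu_z=\tan\tfrac12\theta_z,\qquad \tanh J^\circ_z=\tan\tfrac12(\tfrac\pi2-\theta_z).
\]
These models are Kramers--Wannier dual. The critical isoradial case is the one in which the
quads are rhombi with half-angles $\theta_z$. For boundary vertices $u,v$ of the same color,
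let $M(u,v):=\langle\sigma_u\sigma_v\rangle$.

Let $\L_n$ be a sequence of quadrangulations for which the largest gap between boundary
vertices on $\T$ tends to zero. Our only assumption is the following.
\begin{quote}
\sps\ There are numbers $m(v)=m_n(v)>0$ and a continuous function $D:\T\times\T\to[0,\infty)$,
vanishing exactly on the diagonal, such that
\[
D_n(u,v):=\frac{m(u)m(v)}{M(u,v)}=D(u,v)+o(1)\quad\text{as }n\to\infty,
\]
uniformly over all pairs of boundary vertices of the same color.
\end{quote}
Thus, after some normalization of the spins, both two-point functions tend to the same limit
$1/D$. By inequality \eqref{TP} below, it suffices to check the convergence away from the
diagonal.

A \emph{discrete domain} is a simply connected open set bounded by an even number of arcs.
They consist alternately of black diagonals (\emph{wired} arcs) and white diagonals
(\emph{free} arcs), and consecutive arcs are joined by single corners. The boundary may be
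arbitrarily rough. Contract each wired arc to one vertex. The FK-Ising measure gives a set of
open black diagonals in the domain the weight
$2^{\#\mathrm{clusters}}\prod_{z\ \mathrm{open}}(e^{2J^\bu_z}-1)$. If there are two arcs, the
\emph{interface} is the curve separating the cluster of the wired arc from the dual cluster of
the free one. Convergence of marked domains is understood in the Carath\'eodory sense
\cite[Sect.~3.2]{CS11}, and the limiting marked prime ends are always assumed distinct.

\subsection{Main results}
\begin{theorem}[\bf boundary rigidity]\label{ThmA}
If \sps\ holds, there are an orientation-preserving homeomorphism $\phi:\T\to\T$ and a
continuous function $\varrho>0$ such that
\[
D(s,t)=\varrho(s)\varrho(t)\,|\phi(s)-\phi(t)|.
\]
\end{theorem}

\begin{theorem}[\bf conformal invariance in the bulk]\label{ThmB}
If \sps\ holds, the graphs $\L_n$ can be redrawn in $\ol\D$ so that each boundary vertex $v$
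is placed at $\phi(v)+o(1)$, the largest diameter of a quad tends to zero, and the following
is true. Let $\O_n$ be any discrete domains which lie in a fixed compact subset of $\D$ and
converge to a marked domain $\O$.

\smallskip
\noindent{\rm(i)} Suppose that there are four arcs. Map $\O$ conformally onto $\D$ so that the
wired arcs become $\{\pm e^{it}:|t|<\alpha\}$. Then
\[
\P_{\O_n}[\,\text{the two wired arcs are connected}\,]\ \to\ \tan\tfrac12\alpha .
\]

\noindent{\rm(ii)} Suppose that there are two arcs. Then the Loewner driving process of the
interface converges in law, locally uniformly in time, to $\sqrt{16/3}\,B_t$.
\end{theorem}

The limit in (i) is the crossing formula of \cite{CS12}, written for two wired arcs which are
not wired to each other. The convergence in (ii) is that of driving processes; we do not treat
the uniform topology on curves.

\begin{remark}
(a) By the formula of \cite[Theorem~1.1]{Ga}, \sps\ holds for arbitrary rhombus tilings of
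regular $2n$-gons, with $m=n^{-1/2}$ and $D(s,t)=\frac12|s-t|$.

(b) The vanishing of $D$ on the diagonal cannot be dropped. For $n$ quads around one black
vertex, with $\theta_z\to0$ fast enough, one can make $D_n\to1$ off the diagonal for both
colors.

(c) Let $\L_n$ be random, with a law invariant under exchanging the colors and replacing
$\theta$ by $\frac\pi2-\theta$. If the black kernel $D_n$ converges in probability to a
deterministic $D$ as in \sps, so does the white one. Hence, for such models, self-averaging of
the boundary two-point function implies quenched conformal invariance. We do not prove
self-averaging here.
\end{remark}

\subsection{Organization of the paper}
Sect.~\ref{S2} concerns a fixed graph. Two boundary observables define an s-embedding into the
upper half-plane $\H$, and the primitives of all observables obey an argument principle.

In Sect.~\ref{S3} we construct a limiting ``Hilbert transform'' on the boundary, with a kernel
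as yet unknown. Self-duality says that the limits of primitives form a \emph{complex} vector
space, although the discrete ones form only a real space.

The main step is in Sect.~\ref{S4}. Evaluation at an interior point is a real-linear
functional on this space. On zero-free functions of index zero, its antilinear part is smaller
than its linear part. A Wiener--Hopf problem supplies families of such functions parametrized
by the whole plane, so the antilinear part vanishes by Liouville's theorem. This gives $Q\to0$
and Theorem~\ref{ThmA}. The use of zero-free families with an exponential parameter is
inspired by the Gleason--Kahane--\.Zelazko theorem and by the solution of Calder\'on's problem
in \cite{AP}.

Theorem~\ref{ThmB} is proved in Sect.~\ref{S5}. We have no control of the shapes of the tiles,
so we use a comparison principle in place of the regularity theory of \cite{Ch,CLR}. Two
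analytic lemmas are proved in the Appendix.

\section{Fermionic observables and s-embeddings. Basic facts}\label{S2}

In this section $\L$ is a fixed quadrangulation with $2N$ boundary vertices.

\subsection{Propagation equation. Boundary values}
Two corners are \emph{adjacent} if they are consecutive sides of a quad; such a pair is an
\emph{angle} of this quad. The resulting graph on corners has a double cover branching around
each quad and each interior vertex. A \emph{solution} is a real function $Y$ on this cover,
with opposite values on the two sheets, such that
\begin{equation}\label{Prop}
Y(c)=Y(c')\cos\theta_z+Y(c'')\sin\theta_z .
\end{equation}
Here $c'$ and $c''$ are the neighbors of $c$ in a quad $z$ which contain $c^\bu$ and $c^\circ$,
respectively; see \cite{CCK,Ch}. Equivalently, the values of $Y$ on the eight lifts of the
sides of $z$ are $A\cos(\alpha_j-\alpha)$, where $\alpha_j$ increases alternately by
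$\theta_z$ and $\frac\pi2-\theta_z$. So two adjacent values determine $Y$ on $z$, and $Y$
either vanishes on $z$ or changes sign exactly once around it.

It also follows that, for any solutions $Y,Y'$, the rule $H(c^\bu)-H(c^\circ)=Y(c)Y'(c)$
defines a function $H$ on vertices, up to a constant. For $Y'=Y$ we denote it by $H_Y$. Orient
the boundary counterclockwise. Put $e(c)=1$ if a boundary corner $c$ runs from white to black,
and $e(c)=-1$ otherwise. Then
\begin{equation}\label{Green}
\sum_{c\in\partial\L}e(c)Y(c)Y'(c)=0 .
\end{equation}

To assign signs to boundary values, we continue $Y$ from a boundary corner to the next one
through the quads at their common vertex, and insert a factor $-1$ \emph{if this vertex is
black}. With this convention the boundary values change sign after a full turn. Formulas
containing $\sign(c-v)$ refer to the order within one fixed turn.

We use two known facts. The first is the existence of the FK observable \cite{Sm,CS12}, which
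holds on every planar graph \cite{CCK,Ch}. Let $I$ be an arc of boundary corners with $e=1$ on
its first corner and $e=-1$ on its last one. Let $I'$ be the complementary arc, including the
same two end corners. Wire the black vertices of $I$, and dually the white vertices of $I'$.
For black $b$, let $y(b)>0$ be the probability that $b$ is connected to $I$. For white $w$,
let $y(w)>0$ be the probability that $w$ is dually connected to $I'$. Then there is a solution
with boundary values
\begin{equation}\label{Dob}
-e(c)\,y(c^\circ)\ \ \text{on }I,\qquad\text{followed by}\qquad y(c^\bu)\ \ \text{on }I'.
\end{equation}
If $I$ or $I'$ has only two corners, this gives solutions with boundary values
\[
X_b(c)=\sign(c-b)M(b,c^\bu),\qquad X_w(c)=e(c)\sign(c-w)M(w,c^\circ).
\]
The second fact is total positivity \cite{Lis}: for boundary vertices of one color in cyclic
order,
\begin{equation}\label{TP}
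M(u_1,u_3)M(u_2,u_4)\le M(u_1,u_4)M(u_2,u_3).
\end{equation}
For $u_2=u_3$ this is the Griffiths inequality.

\begin{lemma}[\bf Cauchy formula]\label{LemCauchy}
On the boundary, every solution equals $\sum_b a(b)X_b$, where $a(b)=\frac12(Y(c_b^+)-Y(c_b^-))$
and $c_b^-,c_b^+$ are the corners before and after the black vertex $b$. Moreover,
\begin{equation}\label{Perron}
y(b)=\frac12\sum_{c\in I}M(b,c^\bu)y(c^\circ),\qquad
y(w)=\frac12\sum_{c\in I'}M(w,c^\circ)y(c^\bu)
\end{equation}
for all black vertices $b$ of $I'$ and white vertices $w$ of $I$. For the latter,
\begin{equation}\label{Flux}
\sum_{c,c'\in I:\ c<w<c'}M(c^\bu,c'^\bu)\,y(c^\circ)y(c'^\circ)=1-y(w)^2 .
\end{equation}
\end{lemma}
\begin{proof}
The difference $Y-\sum a(b)X_b$ takes equal values at $c_b^\pm$ for each $b$. Pairing it with
$X_b$ in \eqref{Green} shows that these values are zero. For the solution \eqref{Dob} one has
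$a(b)=\frac12\sum_{c\ni b}y(c^\circ)$ on $I$ and $a(b)=0$ elsewhere. This gives the first
formula in \eqref{Perron}, and exchanging the colors gives the second. Finally,
\[
a(b)\sum_{b'\ne b}\sign(b-b')M(b,b')a(b')=\tfrac14\big(Y(c_b^+)^2-Y(c_b^-)^2\big).
\]
Sum this over the vertices $b<w$ of $I$. The terms with $b'<w$ cancel and the right-hand side
telescopes, which gives \eqref{Flux}.
\end{proof}

\subsection{The half-plane s-embedding}
Fix a boundary corner $c_0$ with $e(c_0)=-1$ and endpoints $b_0,w_0$, and two numbers
$m(b_0),m(w_0)>0$. The rest of the boundary runs from $w_0$ to $b_0$. Put
\[
r(b):=M(b_0,b)/m(b_0),\qquad r(w):=M(w_0,w)/m(w_0).
\]
Let $X^\bu,X^\circ$ be the multiples of $X_{b_0},X_{w_0}$ such that $X^\bu(c)=r(c^\bu)$ and
$X^\circ(c)=e(c)r(c^\circ)$ for boundary corners $c\ne c_0$. Set $\eta:=X^\circ+iX^\bu$ and
$Z_\lambda:=\Im(\lambda\eta)$ for $\lambda\in\C$. Following \cite{Ch}, define $S$ and $Q$ by
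\[
S(c^\bu)-S(c^\circ)=\eta(c)^2/2i,\qquad Q(c^\bu)-Q(c^\circ)=|\eta(c)|^2/2 .
\]
With suitable additive constants, at boundary vertices one has
\begin{equation}\label{SQ}
S(v)=x(v)+\tfrac i2r(v)^2,\qquad Q(v)=\pm\tfrac12r(v)^2,
\end{equation}
where the real function $x$ increases by $\Delta x(c):=r(c^\bu)r(c^\circ)$ along each
$c\ne c_0$.

The next proof uses the index count of \cite{GGT}; compare \cite{KLRR} for $N=2$.

\begin{proposition}\label{PropEmb}
The map $S$ sends all quads to simple, positively oriented quadrilaterals. They tile the
polygon lying above the broken line \eqref{SQ} and below the segment $S(c_0)$.
\end{proposition}
\begin{proof}
Fix $\lambda\ne0$ and give each angle $(c,c')$ the weight
$\frac12|\sign Z_\lambda(c)-\sign Z_\lambda(c')|$. A quad has total weight $1$, unless
$Z_\lambda$ vanishes on it. An interior vertex has total weight at least $1$, unless
$Z_\lambda$ vanishes on all its quads.

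The boundary vertices have total weight at least $N-1$. Indeed, if
$\Re\lambda\Im\lambda\ge0$, the boundary values have a fixed strict sign on the $N$ corners
with $e=1$. By our sign convention, each of the $N-1$ gaps between them has weight at least
$1$. If $\Re\lambda\Im\lambda<0$, the same applies to the $N-1$ corners $c\ne c_0$ with $e=-1$
and the $N-2$ gaps between them. The remaining gap contains two black vertices and completes
the turn, so it also has weight at least $1$.

By Euler's formula, the number of quads exceeds the number of interior vertices by $N-1$.
Hence $n_0\le n_1$, where $n_0$ counts the zero quads and $n_1$ counts the interior vertices
surrounded by them. Glue the zero quads along common sides. In each component, the number of
quads exceeds the number of interior vertices by $\frac12l-\chi$. Here $\chi\le1$ is the Euler
characteristic, and the boundary length $l$ is at least $4$, since there are no double edges.
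So there are no zero quads, and all the inequalities above are equalities. In particular, every
vertex has weight at most $1$.

As $\lambda$ is arbitrary, adjacent values of $\eta$ are independent over $\R$, and $\arg\eta$
turns monotonically by $\pi$ around each quad. It is also monotone around each vertex, because
a reversal would produce two sign changes for some $\lambda$. The angles of $S(z)$ are twice
the increments of $\arg\eta$ and add up to $2\pi$. Thus all $S(z)$ are simple and have the same
orientation.

The boundary polygon consists of a graph and a chord, so its winding numbers are $0$ or
$\pm1$. The chord starts above the graph, because $r(b)<r(b_0)$ for $b\ne b_0$. Hence the
orientation is positive, and the polygon is covered exactly once.
\end{proof}

We identify $\L$ with this tiling. Each quad is tangential, and $Q$ extends linearly, with
$|\nabla Q|=1$, to the four triangles joining its sides to its center \cite{Ch}. By \eqref{SQ},
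\begin{equation}\label{Qbound}
|Q(\xi)|\le\Im\xi\quad\text{at all points $\xi$ of the tiling.}
\end{equation}

\subsection{Primitives. Argument principle. Lipschitzness}
On each quad $z$, a solution $Y$ coincides with $Z_F$ for a unique $F=F_Y(z)\in\C$. Its
\emph{primitive} $f_Y$ is defined by $f_Y(c^\bu)-f_Y(c^\circ)=Y(c)\eta(c)$. The functions $f_Y$
and $H_Y$ extend continuously to the tiling by the formulas
\begin{equation}\label{fH}
f_Y(\xi)=F\xi+i\ol FQ(\xi)+\const,\qquad H_Y(\xi)=\Im(F^2\xi)+|F|^2Q(\xi)+\const
\end{equation}
on each quad. Since $|\nabla Q|=1$, the Jacobian of $f_Y$ is nonnegative.

\begin{lemma}[\bf argument principle]\label{LemAP}
The curve $f_Y(\partial\L)$ has nonnegative winding numbers, and $f_Y$ omits every point off
this curve around which the winding number is zero. If $Y$ has no zeros and changes sign at
least three times around an interior vertex $v$, then the quads at $v$ cover almost every
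point near $f_Y(v)$ at least twice.
\end{lemma}
\begin{proof}
Let $Y$ have no zeros. The image of the boundary of a quad is a quadrilateral. Its angles are
the increments of $\arg\eta$, with $\pi$ added at the one angle where $Y$ changes sign. They
add up to $2\pi$, so this quadrilateral is simple and positively oriented. If $Y$ changes sign
$j$ times around $v$, the angles at $f_Y(v)$ add up to $(j+1)\pi$. This proves the last claim.

The image of the quad lies in the closed quadrilateral, since $f_Y$ is the limit of the
sense-preserving maps $F\xi+it\ol FQ+\const$ as $t\uparrow1$. So the image of $f_Y$ lies in the
closure of the set where the winding number is positive. For general $Y$, apply this to
$Y+Z_\lambda$ with generic $\lambda\to0$.
\end{proof}

\begin{lemma}[\bf Lipschitzness]\label{LemLip}
Let a disc $B=B(\xi_0,\rho)$ lie in the tiling. Assume that $|Q|\le\rho/100$ on $B$ and that
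the quads meeting $B$ have diameters at most $\rho/100$. If $|f_Y|\le A$ on $B$, then
$|F_Y|\le20A/\rho$ on the quads meeting $B(\xi_0,\rho/3)$.
\end{lemma}
\begin{proof}
Let $|\lambda|>20A/\rho$. Then $|f_{Y-Z_\lambda}(\xi)+\lambda\xi|\le|\lambda|\rho/10$ on $B$. So
this map has degree one on $B$ over all values near those taken in $B(\xi_0,\rho/2)$. By
Lemma~\ref{LemAP}, if $Y-Z_\lambda$ has no zeros, it changes sign only once around each vertex
of that smaller disc.

Suppose that $z$ meets $B(\xi_0,\rho/3)$, that $|F_Y(z)|>20A/\rho$, and that
$F_Y(z')\ne F_Y(z)$ for a quad $z'$ sharing a corner $c$ with $z$. Take $\lambda$ strictly
between $F_Y(z)$ and $F_Y(z')$, close to the former. Then $Y-Z_\lambda$ vanishes at $c$. It has
the same strict sign at the two neighbors of $c$ around $c^\bu$, because $\arg\eta$ is
monotone and $F_Y(z)-\lambda$, $F_Y(z')-\lambda$ point in opposite directions. A small change
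of $\lambda$ now creates two sign changes, hence at least three, which is impossible.

Therefore $F_Y\equiv F_Y(z)$ on $B(\xi_0,\rho/3)$. By \eqref{fH}, the oscillation of $f_Y$
there exceeds $2A$, a contradiction.
\end{proof}

\section{The boundary Hilbert transform}\label{S3}

From now on \sps\ is assumed. We pass to subsequences freely until Sect.~\ref{S43}. Let
$\omega(\ve):=\max_{|s-t|\le\ve}D(s,t)$, so that $\omega(\ve)\to0$ as $\ve\to0$. Define a
measure on $\T$ by giving each boundary corner the mass $\nu_n(c):=m(c^\bu)m(c^\circ)$. Note
that $m(v)^2=D_n(v,v)\to0$ uniformly.

\subsection{A priori estimates}
The next lemma says that large correlations of one color force small correlations of the
other. It is our only upper bound at microscopic distances.

\begin{lemma}\label{LemKey}
Let arcs $I_1,I_2$ have at most one common corner and lie in an arc of length $\ve<\pi$. Then,
uniformly in these arcs,
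\[
\Sigma:=\sum_{c\in I_1,\,c'\in I_2}\frac{\nu_n(c)\nu_n(c')}{D_n(c^\bu,c'^\bu)}\le4\omega(\ve)+o(1).
\]
The same holds for the other color.
\end{lemma}
\begin{proof}
After exchanging $I_1$ and $I_2$ if necessary, we can choose $I\supset I_1$ and $I'\supset I_2$
as in \eqref{Dob}. Put $A:=\sum_{c'\in I_2}m(c'^\circ)y(c'^\bu)>0$. By \eqref{Perron}, for
$c\in I_1$ and $c'\in I_2$,
\[
y(c^\circ)\ge\frac{A\,m(c^\circ)}{2\omega(\ve)+o(1)},\qquad
y(c'^\bu)\ge\frac12\sum_{c\in I_1}M(c^\bu,c'^\bu)y(c^\circ).
\]
Since $\Sigma=\sum M(c^\bu,c'^\bu)m(c^\circ)m(c'^\circ)$, this gives
$A\ge A\Sigma/(4\omega(\ve)+o(1))$.
\end{proof}

Splitting an arc of length $\ve$ at its median, we see that its $\nu_n$-mass is at most
$4\omega(\ve)+o(1)$. So we may assume that $\nu_n\to\nu$, a finite measure without atoms.

\begin{lemma}\label{LemInf}
For every $t_0\in\T$, the integral $\int D(t_0,t)^{-2}d\nu(t)$ diverges on each side of $t_0$.
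In particular, $\nu$ has full support.
\end{lemma}
\begin{proof}
Let $I,I'$ approximate two half-circles meeting at $t_0$, with $I'$ on the side in question.
Consider the measures $\mu_n(c):=y(c^\circ)m(c^\bu)$ on $I$ and $\mu_n'(c):=y(c^\bu)m(c^\circ)$
on $I'$. By \eqref{Flux} and its dual, applied at the median, they give mass at most
$2\omega(\ve)^{1/2}+o(1)$ to an arc of length $\ve$. Let $\mu,\mu'$ be their limits, which are
finite and have no atoms. By \eqref{Perron}, $\mu=q\nu$ and $\mu'=p\nu$, where
\[
q(s)=\frac12\int_{I'}\frac{d\mu'(t)}{D(s,t)},\qquad p(t)=\frac12\int_I\frac{d\mu(s)}{D(s,t)} .
\]
The ratios $y(w)/m(w)$ are bounded on compact subsets of the interior of $I$. So
Lemma~\ref{LemKey} allows us to pass to the limit in \eqref{Flux}:
\begin{equation}\label{FluxLim}
\iint_{s'<s<s''}\frac{d\mu(s')\,d\mu(s'')}{D(s',s'')}=1\quad\text{for every $s$ inside $I$.}
\end{equation}
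Apply \eqref{TP} to $s\in I$, $t_0$, a point $t\in I'$ near $t_0$, and the midpoint of $I'$.
This gives $D(s,t)\ge\const\cdot D(t_0,t)$, and hence $p(t)\le\const/D(t_0,t)$. If the integral
in the statement converged, $q$ would therefore be bounded near $t_0$.

Let $s\to t_0$ in \eqref{FluxLim}. The pairs lying within distance $\ve$ of $t_0$ contribute
$O(\omega(\ve))$ by Lemma~\ref{LemKey}. The contribution of the other pairs tends to zero,
since $\mu$ has no atoms. This contradicts \eqref{FluxLim} for small $\ve$.
\end{proof}

\subsection{Choice of the marked corner}
Suppose that the marked corners $c_0=c_0(n)$ tend to a point $t_0$. Exchanging the names of the
colors if necessary, we may assume $e(c_0)=-1$. Away from $t_0$ one has
$r(v)\sim m(v)/D(t_0,v)$. By Lemma~\ref{LemInf}, the functions $x$ in \eqref{SQ}, suitably
translated, converge to a homeomorphism $x:\T\setminus\{t_0\}\to\R$ with
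$dx=D(t_0,t)^{-2}d\nu$. The broken lines \eqref{SQ} converge locally to $\R$, and the heights
of both ends of $S(c_0)$ tend to infinity. Thus the tilings exhaust $\H$.

We use $x$ as the boundary coordinate and put
\begin{equation}\label{Kdef}
K_n(u,v):=\frac{M(u,v)}{r(u)r(v)},\qquad K(x(s),x(t)):=\frac{D(t_0,s)D(t_0,t)}{D(s,t)} .
\end{equation}
For both colors, $K_n\to K$ locally uniformly off the diagonal. By \eqref{TP}, $K_n(u,v)$
decreases as $v$ moves away from $u$.

\begin{lemma}\label{LemTail}
The corners $c_0$ can be chosen so that, for every $R$,
\[
\lim_{\ve\to0}\limsup_{n\to\infty}\sum_{|c-t_0|<\ve}\Delta x(c)
\max_{|x(b)|,|x(b')|\le R}|K_n(c^\bu,b)-K_n(c^\bu,b')|=0,
\]
and similarly for the other color.
\end{lemma}
\begin{proof}
Take a closed arc $J$ and points $s,s'\notin J$, all with rational coordinates, and approximate
$s,s'$ by black vertices. The function $\psi(b):=D_n(b,s')/D_n(b,s)$ is bounded on $J$, and is
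monotone there by \eqref{TP}. For $c_0\in J$ put
\[
g_\ve(c_0):=\sum_{c\in J:\ |c-c_0|<\ve}\nu_n(c)\,
\frac{|\psi(c^\bu)-\psi(c_0^\bu)|}{D_n(c^\circ,c_0^\circ)},
\]
and set $g_\ve:=0$ off $J$. Expand the difference into consecutive increments of $\psi$ and
apply Lemma~\ref{LemKey} to the pairs separated by each increment. This gives
$\int g_\ve\,d\nu_n\le\const\cdot\omega(3\ve)+o(1)$.

List all choices of $(J,s,s')$ and of the color, each infinitely often. For the $j$-th entry
choose $\ve_j$ so that this bound is less than $4^{-j-1}\nu(\T)$ for large $n$. By Markov's
inequality and a diagonal argument, there are corners $c_0(n)$ such that, for every $j$, the
$j$-th quantity $g_{\ve_j}(c_0)$ is at most $2^{-j}$ for large $n$.

Given $R$, take $x(s)<-R$, $x(s')>R$ and a small $J$ with $t_0$ in its interior. By
monotonicity, the summand in the statement is at most
\[
\Delta x(c)\,|K_n(c^\bu,s)-K_n(c^\bu,s')|=\frac{D_n(b_0,s)}{D_n(c^\bu,s')}\cdot
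\nu_n(c)\,\frac{|\psi(c^\bu)-\psi(b_0)|}{D_n(c^\circ,w_0)} .
\]
The first factor on the right is bounded, and the claim follows.
\end{proof}

\subsection{The limiting operator}
We fix $c_0$ as in Lemma~\ref{LemTail}. Let $H^1_c$ be the space of compactly supported
complex functions on $\R$ with derivative in $L^2$.

\begin{proposition}\label{PropK}
There is a real orthogonal operator $\cK=-\cK^*$ on $L^2(\R)$, with kernel
$\frac12\sign(x-x')K(x,x')$ off the diagonal, which has the following properties.

\smallskip
\noindent{\rm(i)} For $h\in H^1_c$ one has $\|\cK h'\|_1\le\const(\supp h)\|h'\|_2$ and
$\int\cK h'=0$.

\smallskip
\noindent{\rm(ii)} Put $Th(x):=\int_{-\infty}^x\cK h'$ and $P^\pm h:=\frac12(h\pm iTh)$. For every
piecewise linear $h\in H^1_c$ there are solutions $Y_h$ on $\L_n$ such that
$f_{Y_h}-P^+h(x)\to0$ uniformly on $\partial\L_n$.
\end{proposition}
\begin{proof}
\emph{Step 1: indicators.} Let $E$ be a bounded interval, with its endpoints moved to nearby
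white vertices. Write $\Delta x(b):=\sum_{c\ni b}\Delta x(c)$ and
\[
Y_E^\bu:=-\sum_{b\in E}\frac{\Delta x(b)}{2r(b)}X_b .
\]
These are exactly the terms with $b\in E$ in the Cauchy formula for $X^\circ$. Hence, on
boundary corners $c\ne c_0$,
\begin{equation}\label{YE}
Y^\bu_E(c)=1_E(c^\bu)X^\circ(c)-k_E^\bu(c^\bu)X^\bu(c),
\end{equation}
where
\[
k_E^\bu(b)=\begin{cases}
\frac12\sum_{b'\in E}\sign(b-b')K_n(b,b')\Delta x(b'),& b\notin E,\\[2pt]
\const-\frac12\sum_{b'\notin E\cup\{b_0\}}\sign(b-b')K_n(b,b')\Delta x(b'),& b\in E.
\end{cases}
\]
Regard $k_E^\bu$ as a step function of $x$. It is additive in $E$, increases on $E$, and
decreases on each side of $E$.

Identity \eqref{Green} with $Y=Y'=Y_E^\bu$ shows that $2\int_Ek_E^\bu$ is the difference of the
values of $r^2$ at the endpoints of $E$, so it tends to zero. If $E,E'$ have disjoint
interiors, Lemma~\ref{LemKey} gives
\[
\int_{E'}k_E^\bu\ \to\ \frac12\iint_{E'\times E}\sign(x-x')K(x,x')\,dx\,dx' .
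\]
It also shows that, within a bounded region, these integrals are uniformly small when either
interval is short. By additivity, the primitives of $k_E^\bu$ converge locally uniformly to a
continuous function. Being piecewise monotone, the functions $k_E^\bu$ therefore converge in
$L^1_{\rm loc}$ to a function $k_E$, and stay locally bounded away from the endpoints of $E$.

The same construction with the other color gives solutions
$Y_E^\circ=1_E(c^\circ)X^\bu+k_E^\circ(c^\circ)X^\circ$. The limit $k_E$ is determined by $K$
alone, so \emph{$k_E^\circ$ has the same limit}. This is where self-duality enters.

\smallskip
\emph{Step 2: isometry.} Let $E,E'$ have no common endpoint, and apply \eqref{Green} to
$Y_E^\bu$ and $Y_{E'}^\circ$. The terms containing $(X^\bu)^2$ and $(X^\circ)^2$ cancel in
pairs, except for $o(1)$ at the endpoints. Near $t_0$ the summands are $O(\nu_n(c))$. Near any
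other point, one of $k_E^\bu$, $k_{E'}^\circ$ is bounded. Hence
\begin{equation}\label{Iso}
\int k_Ek_{E'}\,dx=|E\cap E'| .
\end{equation}
As $E'\to E$, Step 1 gives $k_{E'}\to k_E$ in $L^1_{\rm loc}$. The convergence also holds in
$L^2$ away from the endpoints, because $K^2\,dx\,dx'=D^{-2}\,d\nu\,d\nu$. These functions are
uniformly bounded below near the right endpoint and above near the left one. So Fatou's lemma
gives $\|k_E\|_2^2\le|E|$. By additivity $k_E$ is then $L^2$-continuous in $E$, and \eqref{Iso}
holds for all intervals.

Thus $\cK1_E:=k_E$ extends to an isometry. It is antisymmetric by Step 1, hence orthogonal.

\smallskip
\emph{Step 3: primitives.} Let $h$ be real and piecewise linear. Move its nodes to white
vertices, and let $Y$ and $k$ be the combinations of $Y_E^\bu$ and $k_E^\bu$ corresponding to
the step function $h'$. By \eqref{YE}, the increment of $f_Y$ along a boundary corner
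$c\ne c_0$ is
\begin{equation}\label{Incr}
(ih'-k)\Delta x(c)+e(c)\big(h'r(c^\circ)^2-ik\,r(c^\bu)^2\big).
\end{equation}
Since $\int h'=0$, we have $Y(c_0)=0$. For the same reason, Lemma~\ref{LemTail} shows that the
integral of $|k|$ near infinity is uniformly small. When \eqref{Incr} is summed up to a white
vertex, the last term cancels and the preceding one telescopes to $o(1)$. So
$f_Y\to ih-Th=2iP^+h$ uniformly on white vertices, and $\int\cK h'=0$. The same tail bound,
together with the isometry, proves (i).

It remains to control black vertices. The real part of a single increment \eqref{Incr} is
$o(1)$. With $b=c^\bu$, its imaginary part is
\[
\pm\frac12\sum_{b'}\sign(c-b')\,\gamma(b,b')\,h'(b')\Delta x(b'),\qquad
\gamma(b,b'):=\frac{M(b_0,b)M(b,b')}{M(b_0,b')}\le1 .
\]
If $b$ stays away from $t_0$, then $\gamma(b,b')\to0$ unless $b'$ is close to $b$, so the sum is
$o(1)$. If $b$ is close to $t_0$, then by \sps\ the ratios $\gamma(b,b')/\gamma(b,b'')$ are
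close to $1$ for $b',b''\in\supp h$. The sum is again small, because $\int h'=0$.

So $f_Y\to2iP^+h$ on the whole boundary. The other color gives solutions with $f_Y\to2P^+h$.
Together they prove (ii) for complex $h$.
\end{proof}

\section{The Liouville argument}\label{S4}

\subsection{Evaluation functionals}
Let $\cA$ be the complex vector space of functions
\[
\Phi(x)=\lambda x+\kappa+P^+h(x),\qquad\lambda,\kappa\in\C,\quad h\in H^1_c .
\]
For piecewise linear $h$ put $\Phi_n(\xi):=\lambda\xi+i\ol\lambda Q(\xi)+\kappa+f_{Y_h}(\xi)$.
This is a primitive of $Z_\lambda+Y_h$.

Fix a free ultrafilter on the indices $n$. Let $\xi=(\xi_n)$ be a bounded sequence of points of
the tilings, and let $\xi_\infty$, $Q_\xi$ and $\ell_\xi(\Phi)$ be the limits of $\xi_n$,
$Q(\xi_n)$ and $\Phi_n(\xi_n)$ along the ultrafilter. By Lemma~\ref{LemAP}, a primitive takes
values in the convex hull of its boundary values. So $\ell_\xi$ is well defined and
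real-linear, and $|\ell_\xi(\Phi)|\le\sup|\Phi|$ if $\lambda=0$. It therefore extends to
$\cA$. Write
\[
\ell_\xi(\Phi)=L_\xi^+\Phi+\ol{L_\xi^-\Phi}
\]
with complex-linear $L_\xi^\pm$. Then $L_\xi^+1=1$, $L_\xi^-1=0$, $L_\xi^+x=\xi_\infty$ and
$L_\xi^-x=-iQ_\xi$.

Call $\Phi$ \emph{zero-free} if it has no real zeros and $(\lambda,\kappa)\ne(0,0)$. Its index
$\ind\Phi$ is the winding number along $\R$ of $\Phi$ if $\lambda=0$, and of $\Phi/(x+i)$
otherwise.

\begin{lemma}\label{LemInd}
A zero-free $\Phi\in\cA$ has $\ind\Phi\ge0$. If $\ind\Phi=0$, then
$|L_\xi^-\Phi|<|L_\xi^+\Phi|$ for every $\xi$; in particular, $\ell_\xi(\Phi)\ne0$.
\end{lemma}
\begin{proof}
Let $\delta:=\frac12\inf|\Phi|$. Assume first that $h$ is piecewise linear and that $\lambda=0$
or $\lambda^2\notin\R$. We claim that for large $n$ the curve $\Phi_n(\partial\L_n)$ winds
$\ind\Phi$ times around each point of $B(0,\delta)$. For $\lambda=0$ this is
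Proposition~\ref{PropK}. For $\lambda^2\notin\R$, \eqref{Qbound} shows that
$\xi+i(\ol\lambda/\lambda)Q(\xi)$ lies in $\ol\H$ and has modulus at least
$\const(\lambda)|\xi|$. So the part of the curve $\Phi_n/\lambda$ coming from a neighborhood of
$t_0$ is a half-turn far from the origin, and the claim follows.

Lemma~\ref{LemAP} now gives $\ind\Phi\ge0$, and $|\ell_\xi(\Phi)|\ge\delta$ if $\ind\Phi=0$. By
approximation, both statements hold for all zero-free $\Phi$. Applied to all $e^{i\alpha}\Phi$,
the second one gives $\big||L^+_\xi\Phi|-|L^-_\xi\Phi|\big|\ge\delta$.

To find the sign, we may again take $h$ piecewise linear. Since $\xi$ was arbitrary, for a set
of $n$ in the ultrafilter the loop $\alpha\mapsto\Phi_n\cos\alpha+(i\Phi)_n\sin\alpha$ avoids
zero at every point of the tiling inside a given large square. Its winding number is constant
on this connected set, and equals $1$ at boundary points. Hence
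$|L^+_\xi\Phi|\ge|L^-_\xi\Phi|$.
\end{proof}

\begin{lemma}[\bf boundary values]\label{LemBV}
Let $f=P^+h$ and $x_0\in\R$. Then $\ell_\xi(f)\to f(x_0)$ as $\xi_\infty\to x_0$.
\end{lemma}
\begin{proof}
Fix $\delta>0$. For $|u|=1$ consider $\Phi:=x-x_0+\ve\,(u(f-f(x_0))+i\delta)$. If
$|\xi_\infty-x_0|\le\ve\delta$, then $\zeta:=\ell_\xi(\Phi)$ is $O(\ve)$. Suppose that
$\Im\zeta<0$. At points where $\Re\Phi=\Re\zeta$ one has $x-x_0=O(\ve)$, and so $\Im\Phi>0$
there if $\ve$ is small. Thus $\Phi-\zeta$ avoids the closed negative imaginary axis and has
index zero. This contradicts $\ell_\xi(\Phi-\zeta)=0$.

So $\Im\zeta\ge0$. By \eqref{Qbound}, this gives $\Im[u(\ell_\xi(f)-f(x_0))]\ge-3\delta$ for
all $u$.
\end{proof}

\subsection{Flatness}
The next two lemmas are proved in the Appendix.

\begin{lemma}[\bf Wiener--Hopf family]\label{LemWH}
Let $\beta\in C_c^\infty(\R;\C)$ and let $g$ be a polynomial of degree at most one. There is a
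family $h_k\in H^1_c$, supported in $\supp\beta$, linear in $g$ and meromorphic in $k\in\C$,
such that $h_k=k\beta g+O(k^2)$ at $k=0$ and
\[
\Phi_k=e^{k\beta}\,\ol{\Psi_k},\qquad\text{where}\quad\Phi_k:=g+P^+h_k,\quad
\Psi_k:=\ol g-P^+\ol{h_k} .
\]
\end{lemma}

\begin{lemma}\label{LemNull}
Let $\Phi_k$ be meromorphic in $k\in\C$, with values in $H^1_{\rm loc}(\R)$. If $\Phi_0$ is
defined and has no real zeros, then $\Phi_k$ has no real zeros for almost every $k$.
\end{lemma}

Note that both $\Phi_k$ and $\Psi_k$ belong to $\cA$. When they are zero-free, comparing
arguments gives
\begin{equation}\label{IndSum}
\ind\Phi_k+\ind\Psi_k=\deg g .
\end{equation}

\begin{proposition}\label{PropFlat}
$Q\to0$ uniformly on bounded sets.
\end{proposition}
\begin{proof}
Take $g=1$. By Lemmas~\ref{LemInd}, \ref{LemNull} and \eqref{IndSum}, $\Phi_k$ has index zero
for almost every $k$. So the meromorphic function $L_\xi^-\Phi_k/L_\xi^+\Phi_k$ is bounded by
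$1$ on the whole plane. It vanishes at $k=0$, hence identically. Differentiating at $k=0$ gives
$L_\xi^-P^+\beta=0$. By density,
\begin{equation}\label{Lminus}
L_\xi^-P^+h=0\quad\text{for all }h\in H^1_c\text{ and all }\xi .
\end{equation}

Now suppose that $Q_\xi\ne0$ for some $\xi$. Let $\xi'$ be any other sequence with
$\Im\xi'_\infty>0$. Take $g=x-a$, where $a=a(k)$ is determined by $L_{\xi'}^+\Psi_k=0$, that is,
\[
a=\ol{\xi'_\infty}-\ol{L^+_{\xi'}P^+\ol{h_k}} .
\]
This is a linear equation for $a$. Its solution is meromorphic in $k$, with
$a(0)=\ol{\xi'_\infty}\notin\R$. So $\Phi_k$ and $\Psi_k$ are zero-free for almost every $k$.
Lemma~\ref{LemInd} excludes $\ind\Psi_k=0$, and \eqref{IndSum} gives $\ind\Phi_k=0$. By
\eqref{Lminus},
\[
|L_\xi^+\Phi_k|>|L_\xi^-\Phi_k|=|Q_\xi|>0 .
\]
By Liouville's theorem, $L_\xi^+\Phi_k$ is constant. Its derivative at $k=0$ is
\[
L_\xi^+P^+h+\ol{L^+_{\xi'}P^+\ol h}=0,\qquad h=\beta\cdot(x-\ol{\xi'_\infty}).
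\]
Here $h\in C_c^\infty$ is arbitrary. Thus $\ell_{\xi'}(P^+h)=L^+_{\xi'}P^+h$ does not depend on
$\xi'$. For real $h\ne0$ the function $P^+h$ is not constant, so this contradicts
Lemma~\ref{LemBV}.

Hence $Q_\xi=0$ for every bounded sequence and every ultrafilter, which is the claim.
\end{proof}

\subsection{Identification of the kernel. Proof of Theorem~\ref{ThmA}}\label{S43}
Along an edge of the tiling, $Q$ varies at unit speed. So Proposition~\ref{PropFlat} implies
that the diameters of the quads meeting a bounded set tend to zero.

By Lemma~\ref{LemLip}, the bounded functions $f_{Y_h}$ are locally uniformly Lipschitz in $\H$.
Let $f$ be a subsequential limit, let $\xi_0$ be a point where $f$ is differentiable, and put
$\lambda:=\partial f(\xi_0)$. If $\ol\partial f(\xi_0)\ne0$, the map $f-\lambda\xi$ has degree
$-1$ on a small disc around $\xi_0$. This is impossible, since it is a uniform limit of the
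maps $f_{Y_h-Z_\lambda}$, whose Jacobians are nonnegative. So $f$ is holomorphic.

By Lemma~\ref{LemBV}, $f$ is a bounded holomorphic function with boundary values $P^+h$.
Therefore $T$ and $\cK$ are the classical Hilbert transform, and
\[
f(\xi)=\frac1{2\pi i}\int\frac{h(x)\,dx}{x-\xi},\qquad K(x,x')=\frac2{\pi|x-x'|} .
\]
By \eqref{Kdef}, $D(s,t)=\frac\pi2D(t_0,s)D(t_0,t)|x(s)-x(t)|$. With $\phi:=(x-i)/(x+i)$ this is
the formula of Theorem~\ref{ThmA} for $s,t\ne t_0$. Fixing $t$ and letting $s\to t_0$ shows that
$\varrho$ extends continuously and positively to $t_0$. Theorem~\ref{ThmA} is proved.\qed

\smallskip
We record what is needed for the bulk.

\begin{proposition}\label{PropSum}
Along the whole sequence $\L_n$ one can choose $c_0$, a real translation and a dilation of
$S$, and angles $\alpha_n$ so that the following holds.

\smallskip
\noindent{\rm(i)} The tilings exhaust $\H$. On bounded sets, $Q$ and the diameters of the quads
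tend to zero.

\noindent{\rm(ii)} $e^{i\alpha_n}(S(v)-i)/(S(v)+i)-\phi(v)\to0$ uniformly on boundary vertices.

\noindent{\rm(iii)} For every polynomial $g$ of degree at most one there are solutions $U$ with
$F_U\to g$ and $H_U\to\Im\int g^2d\xi$ locally uniformly in $\H$.
\end{proposition}
\begin{proof}
Consider first the subsequence constructed above. Statement (i) has been proved. The kernel
$D$ determines $\phi$ up to a M\"obius automorphism of the disc, which gives (ii).

Applying Lemma~\ref{LemLip} to $Y_h-Z_{f'(\xi_0)}$ on small discs shows that $F_{Y_h}\to f'$
locally uniformly. The Cauchy integrals $f$ are dense among holomorphic functions in $\H$, so a
diagonal argument gives solutions with $F_U\to g$. By \eqref{fH}, the gradient of
$H_U-\Im(g(\xi_0)^2\xi)-|g(\xi_0)|^2Q$ is $O(|\xi-\xi_0|)+o(1)$. Since $Q\to0$, every limit of
$H_U$ has differential $\Im(g^2d\xi)$. This proves (iii).

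So every subsequence has a further subsequence on which the required choices exist. Statements
(i)--(iii) say that countably many quantities tend to zero, and another diagonal argument gives
choices for the whole sequence.
\end{proof}

\section{Convergence theorems}\label{S5}

The drawings in Theorem~\ref{ThmB} are the M\"obius images of the tilings given by
Proposition~\ref{PropSum}(ii). Its conclusions are conformally invariant, so we work in $\H$.
We use only Proposition~\ref{PropSum}, which is unaffected by exchanging the colors.

\subsection{The reduced graph. Comparison principle}
Let $\O_n\to\O$ have wired arcs $A_1,A_3$ and free arcs $A_2,A_4$. Contract each arc to a
vertex. Then delete everything enclosed by a double edge, and merge the two edges. The result
is a quadrangulation $\L_n'$ with four boundary vertices. Each deleted piece was attached to
the rest of the black graph at one vertex. So, by the Edwards--Sokal coupling, the crossing
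probability equals the correlation $M(A_1,A_3)$ on $\L_n'$. Denote it by
$\tan\frac12\theta_n$.

We view the quads of $\L_n'$ as \emph{retained} quads of $\O_n$. Their vertices on the arcs
$A_j$ are called boundary vertices. Every double edge has an endpoint on an arc, so every
deleted piece is cut off by at most two corners. Since the limiting marked points are distinct,
all quads meeting a given compact subset of $\O$ are retained for large $n$.

By Lemma~\ref{LemCauchy}, the solutions on $\L_n'$ have the same boundary values as those on a
single quad with parameter $\theta_n$. A linear change of the pair $(X^\bu,X^\circ)$ on $\L_n'$
therefore gives functions $S',Q'$ whose values at $A_1,\dots,A_4$ are
\begin{equation}\label{Rhomb}
S':\ \cos\theta_n,\ i\sin\theta_n,\ -\cos\theta_n,\ -i\sin\theta_n;\qquad
Q':\ \tfrac12,\ -\tfrac12,\ \tfrac12,\ -\tfrac12 .
\end{equation}
By Proposition~\ref{PropEmb} all quads still have the same orientation, so $S'$ tiles this
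rhombus. The rhombus is convex and $|\nabla Q'|=1$. Hence $S',Q'$ are bounded, and
\begin{equation}\label{Space}
|Q'(v)-Q'(v')|\le|S'(v)-S'(v')|\quad\text{for all vertices }v,v' .
\end{equation}
We may assume that $\theta_n\to\theta\in[0,\frac\pi2]$. Fix $\lambda\in\C$ and put
$H:=\Im(\lambda^2S')+|\lambda|^2Q'$. By \eqref{fH}, $H=H_Y$ for a solution $Y$ on $\L_n'$.

The next lemma is Park's comparison principle (see \cite{Ch}), extended to vertices next to
the boundary.

\begin{lemma}\label{LemComp}
Let $U$ be a solution on $\L_n$ with $|U|\ne|Y|$ on all sides of retained quads. Suppose that
$H_Y-H_U$ is largest, or smallest, at an interior vertex $v$ among all vertices of the retained
quads containing $v$. Then $v$ is joined to a boundary vertex by a corner $c$ with
$|Y(c)|<|U(c)|$.
\end{lemma}
\begin{proof}
The difference $Y^2-U^2$ has a constant sign on the corners at $v$. If the conclusion fails,
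then either $|Y|>|U|$ on all of them, or $|U|>|Y|$ and all quads of $\L_n$ at $v$ are retained.
In both cases the larger of the two solutions changes sign at an angle $(c_1,c_2)$ of a retained
quad at $v$. So do $Y+U$ and $Y-U$.

Let $c_3$ be the other neighbor of $c_1$ in this quad. By \eqref{Prop}, $Z(c_1)Z(c_2)<0$
implies $Z(c_3)/Z(c_1)>1$ for any solution $Z$. Taking $Z=Y\pm U$, we get
$(Y^2-U^2)(c_3)/(Y^2-U^2)(c_1)>1$. Thus the value of $H_Y-H_U$ at $v$ lies strictly between its
values at the endpoints of $c_3$, a contradiction.
\end{proof}

A \emph{chain} is a sequence of vertices, all interior except possibly the last, in which
consecutive ones belong to a common retained quad.

\begin{lemma}\label{LemTouch}
Let $v_n\to\xi_0\in\H$, let $B$ be a disc centered at $\xi_0$, and let $V_n$ be the set of
vertices joined to $v_n$ by chains in $B$. Let $\varphi$ be smooth. Assume that
$(H-\varphi)(v_n)\ge\max_{V_n}(H-\varphi)-o(1)$, and that $(H-\varphi)(v_n)$ exceeds the values
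at the boundary vertices in $V_n$ by a fixed positive amount. Then $\Delta\varphi(\xi_0)\ge0$ or
$\nabla\varphi(\xi_0)=0$.
\end{lemma}
\begin{proof}
Suppose not. Since $\nabla\varphi(\xi_0)\ne0$, Proposition~\ref{PropSum}(iii) lets us prescribe
the Taylor polynomial of $\lim H_U$ of order two at $\xi_0$ to be that of
$\varphi-\frac14\Delta\varphi(\xi_0)|\xi-\xi_0|^2$. Adding a generic $Z_\mu$ with $\mu\to0$, we
ensure that $|U|\ne|Y|$.

On a smaller disc $B'$ one has $H_U-\varphi\ge\const\cdot|\xi-\xi_0|^2-o(1)$. So the maximum of
$H-H_U$ over $V_n\cap B'$ is attained at a vertex tending to $\xi_0$, and is at least
$(H-\varphi)(v_n)-o(1)$. Since $U(c)\to0$, Lemma~\ref{LemComp} shows that this maximum is
attained, up to $o(1)$, at a boundary vertex. This contradicts the assumption.
\end{proof}

\subsection{Weak Beurling-type estimate. Crossing probabilities}
\begin{proposition}\label{PropHarm}
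The functions $H$ converge, uniformly on compact subsets of $\O$, to the bounded harmonic
function with boundary values $\kappa_j:=\lim H(A_j)$ on the four arcs.
\end{proposition}
\begin{proof}
Let $H^*(\xi)$ be the upper limit of $H(v)$ as $n\to\infty$ and $v\to\xi\in\O$. We show that
$H^*$ is subharmonic, with upper limit at most $\kappa_j$ inside the $j$-th arc. The symmetric
statements for the lower limit, and the maximum principle, then finish the proof.

\smallskip
\emph{Subharmonicity.} Otherwise $H^*-\varphi$ has a strict local maximum at some $\xi_0$,
where $\varphi$ is a quadratic polynomial with $\Delta\varphi<0$ and nondegenerate Hessian. By
Lemma~\ref{LemTouch}, $\nabla\varphi(\xi_0)=0$. We exclude this by a standard device from the
theory of viscosity solutions; compare \cite{JLM}. Write $\varphi=q(\xi-\xi_0)+\const$ with a
quadratic form $q$. For small $a$, the maximum of $H^*-\varphi(\cdot-a)$ over a fixed small
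disc is attained near $\xi_0$. By the same lemma it is attained at $\xi_0+a$. Thus
$H^*(\xi_0+a')-H^*(\xi_0+a)\le q(a'-a)$ for all small $a,a'$. Exchanging $a$ and $a'$ gives
$q\ge0$, a contradiction.

\smallskip
\emph{Boundary values.} We adapt the proof of the weak Beurling estimate in \cite{CS11},
replacing the random walk which makes a full turn by a barrier. Let a vertex $v$ lie within
distance $d$ of $\partial\O_n$. Suppose that chains from $v$ in $B(v,R)$ reach no arc other than
$A_j$. Let $u(\rho)$ be the maximum of $(H-\kappa_j)_+$ over the vertices joined to $v$ by
chains in $B(v,\rho)$. We claim that, for fixed $d\le\rho\le R/7$,
\begin{equation}\label{Beur}
u(\rho)\le(1-p)\,u(7\rho)+o(1),
\end{equation}
with an absolute constant $p>0$.

Pass to a subsequence along which $u(7\rho)\to u_0$ and the vertex $v'$ attaining $u(\rho)$
converges to a point $\xi'$. Take an immersed analytic arc of a fixed shape in
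$B(\xi',5\rho)$. It starts next to $\xi'$, passes through this point, goes around
$B(\xi',3\rho)$, crosses itself transversally, and continues a little further. A thin
neighborhood of the arc is the image of a rectangle $\Pi=[0,l]\times[-\frac\pi2,\frac\pi2]$
under a holomorphic immersion sending $1$ to $\xi'$. Here $l$ is an absolute constant.

Consider the chains from $v'$ which lift to $\Pi$, starting near $1$. They cannot approach the
right side of $\Pi$, since $\O_n$ would then contain a loop surrounding a point of
$\partial\O_n$. On $\Pi$ put
\[
\varphi(\zeta):=\kappa_j+(u_0+\delta)\big(1-e^{-l}(\Re e^\zeta-1)\big)+\delta-\delta'|\zeta|^2,
\qquad0<\delta'\ll\delta .
\]
Then $\Delta\varphi<0$ and $\nabla\varphi\ne0$. Also $\varphi\ge\kappa_j+\delta/2$ everywhere, and
$\varphi\ge\kappa_j+u_0+\delta/2$ on the other three sides. If $H(v')\ge\varphi(1)$ for
infinitely many $n$, the maximum of $H-\varphi$ over the lifted chains would contradict
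Lemma~\ref{LemTouch}. Letting $\delta\to0$, we obtain \eqref{Beur} with $p=e^{-l}(e-1)$.

Iteration gives $H(v)\le\kappa_j+\const\cdot(d/R)^\beta+o(1)$ with an absolute $\beta>0$. When a
point of $\O$ approaches a prime end inside the $j$-th arc, $d$ can be taken arbitrarily small
for large $n$. Meanwhile $R$ stays bounded below, because connected sets of small diameter have
small images under the uniformizing maps. This gives the required bound for $H^*$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{ThmB}(i)]
Map $\O$ to the disc as in the statement, with $1\in A_1$. Let $\omega_j$ be the harmonic
measure of $A_j$. Since $\lambda$ was arbitrary, Proposition~\ref{PropHarm} and \eqref{Rhomb}
give
\[
S'\to(\omega_1-\omega_3)\cos\theta+i(\omega_2-\omega_4)\sin\theta,\qquad
Q'\to\omega_1+\omega_3-\tfrac12 .
\]
These limits satisfy \eqref{Space}. On the real axis $\omega_2=\omega_4$. The inner normal
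derivatives of $\omega_1$ and $\omega_3$ at the point $1$ are $-\frac1\pi\cot\frac\alpha2$ and
$\frac1\pi\tan\frac\alpha2$. Hence
\[
\cot\tfrac\alpha2-\tan\tfrac\alpha2\le\big(\cot\tfrac\alpha2+\tan\tfrac\alpha2\big)\cos\theta,
\]
that is, $\cos\alpha\le\cos\theta$. The same computation at the point $i$ gives
$\sin\alpha\le\sin\theta$. Therefore $\theta=\alpha$.
\end{proof}

\subsection{Interfaces}
We follow the martingale method (see \cite{CDHKS}), with crossing probabilities as the
observable.

\begin{proof}[\bf Proof of Theorem~\ref{ThmB}(ii)]
Map $\O_n$ to $\H$ by convergent conformal maps sending the ends of the interface to $0$ and
$\infty$. Say the wired arc goes to the negative half-line. Let $g_t$ and $W_t$ be the Loewner
maps and the driving function. Stop the interface at the first step at which $t+|W_t|\ge R$.
Until then the hull stays in a fixed disc $B(0,R')$. Each step changes $t$ and $W$ by $o(1)$,
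since the mesh tends to zero.

Fix $x>2R'$ and a small $\ve$. Choose a simple path $\Gamma$ of black diagonals which, together
with two corners joining it to the free arc, approximates the semicircle $|\xi-x|=\ve$. Let
$\P'$ be the measure $\P$ conditioned on $\Gamma$ being open. Let $C$ be the event that $\Gamma$
is connected to the wired arc. By part (i), $\P'(C)=O(\ve^{1/2})+o(1)$.

Given an interface $\gamma$ which does not touch $\Gamma$, the region containing $\Gamma$ has
free boundary conditions. Monotonicity in boundary conditions gives
$\P(\Gamma\text{ open}\mid\gamma)\le\P(\Gamma\text{ open})$, so $\P'(\gamma)\le\P(\gamma)$. Hence
the two laws of the interface differ by at most $\P'(C)$ in total variation.

The conditional $\P'$-probability of $C$, given an initial part of the interface, is a
martingale. By the domain Markov property it is a crossing probability in a discrete domain
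with four arcs. Up to the stopping time these domains form a precompact family, so part (i)
applies uniformly. In the notation of that part, $\sin^2\alpha$ is the cross-ratio of the marked
points. Here it equals $4\ve g_t'(x)(g_t(x)-W_t)^{-1}(1+O(\ve))$. After division by
$(\ve/x)^{1/2}$, the martingale is therefore
\[
N_t(x)+O(\ve)+o(1),\qquad N_t(x):=\Big(\frac{x\,g_t'(x)}{g_t(x)-W_t}\Big)^{1/2}.
\]

Let $\tau_n\le\sigma_n$ be any stopping times of the stopped exploration. Let $\chi_n$ be
uniformly bounded and measurable at time $\tau_n$. Letting $n\to\infty$ and then $\ve\to0$, we
get
\[
\E\big[(N_{\sigma_n}(x)-N_{\tau_n}(x))\chi_n\big]\to0\quad\text{for every }x>2R' .
\]
These expectations are uniformly bounded holomorphic functions of $1/x$ near zero, so their
Taylor coefficients tend to zero as well. Since
\[
N_t(x)=1+\frac{W_t}{2x}+\frac{3W_t^2-16t}{8x^2}+O(x^{-3}),
\]
the same asymptotic martingale property holds for $W_t$ and for $W_t^2-\frac{16}3t$. In
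particular,
\[
\E(W_{\sigma_n}-W_{\tau_n})^2=\tfrac{16}3\,\E(\sigma_n-\tau_n)+o(1).
\]
By Aldous' criterion the stopped processes are tight. For every limit, $W_t$ and
$W_t^2-\frac{16}3t$ are continuous martingales up to the stopping time. As $R$ is arbitrary,
L\'evy's characterization gives $W_t=\sqrt{16/3}\,B_t$.
\end{proof}

\appendix
\section{Appendix}

\subsection{The Wiener--Hopf family}
\begin{proof}[\bf Proof of Lemma~\ref{LemWH}]
Since $\cK$ is orthogonal and antisymmetric, $\Pi^\pm:=\frac12(1\pm i\cK)$ are complementary
orthogonal projections on $L^2(\R;\C)$.

We first show that $[\cK,a]$ is compact for every real $a\in C_c(\R)$; this is Kasparov's lemma
on pseudolocal operators. Let $E,E'$ have disjoint closures, with $E$ bounded. Then
$1_E\cK1_{E'}$ is Hilbert--Schmidt, because $K^2dx\,dx'=D^{-2}d\nu\,d\nu$. Put
$E_j:=\{j-\frac12\le a/\ve<j+\frac12\}$ and $a_\ve:=\ve\sum j1_{E_j}$. Modulo compact operators,
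only the blocks $1_{E_j}\cK1_{E_{j\pm1}}$ contribute to $[\cK,a_\ve]$, and their contribution has
norm at most $2\ve$. Letting $\ve\to0$ proves the claim.

Let $J\supset\supp\beta$ be a bounded interval. Since $P^++P^-=1$ and
$\ol{\Psi_k}=g-P^-h_k$, the required identity reads
\[
A_kh_k=(e^{k\beta}-1)g,\qquad A_kh:=h+(e^{k\beta}-1)P^-h .
\]
By Proposition~\ref{PropK}(i), $A_k$ is an entire family of bounded operators on $H_0^1(J)$,
with $A_0=1$. Moreover,
\[
(A_kh)'=(\Pi^++e^{k\beta}\Pi^-)h'+(e^{k\beta})'P^-h,
\]
and the last term is a compact operator applied to $h$. As the commutators
$[\Pi^\pm,e^{k\beta}]$ are compact, so is $A_kA_{-k}-1$. By the analytic Fredholm theorem,
$A_{-k}(A_kA_{-k})^{-1}$ is a meromorphic right inverse of $A_k$, regular at $k=0$. Applying it
to $(e^{k\beta}-1)g$ gives $h_k$. The equation itself shows that $h_k$ vanishes off
$\supp\beta$.
\end{proof}

\subsection{Exceptional parameters}
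\begin{proof}[\bf Proof of Lemma~\ref{LemNull}]
Suppose that $\Phi_{k_0}(x_0)=0$ and that $k_0$ is not a pole. The function
$k\mapsto\Phi_k(x_0)$ is not identically zero. So for some $j\ge0$ the function
$G(k,x):=\partial_k^j\Phi_k(x)$, taken at $x=x_0$, has a simple zero at $k_0$. Near $(k_0,x_0)$
the zeros of $G$ form a continuous curve $k=k(x)$. By the Cauchy formula on a small circle
around $k_0$,
\[
|k(x)-k(x')|\le\const\cdot\int_x^{x'}\oint|\partial_sG(k,s)|\,|dk|\,ds\quad\text{for }x<x' .
\]
Hence this curve is rectifiable. For each $j$, countably many such neighborhoods suffice. So the
exceptional values of $k$ lie on countably many rectifiable curves and have zero area.
\end{proof}

\begin{thebibliography}{CDHKS14}
\bibitem[AP06]{AP} K.~Astala, L.~P\"aiv\"arinta, Calder\'on's inverse conductivity problem in
the plane. \emph{Ann. of Math.} 163 (2006).
\bibitem[Ch20]{Ch} D.~Chelkak, Ising model and s-embeddings of planar graphs. arXiv:2006.14559.
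\bibitem[CCK17]{CCK} D.~Chelkak, D.~Cimasoni, A.~Kassel, Revisiting the combinatorics of the 2D
Ising model. \emph{Ann. Inst. Henri Poincar\'e D} 4 (2017).
\bibitem[CDHKS14]{CDHKS} D.~Chelkak, H.~Duminil-Copin, C.~Hongler, A.~Kemppainen, S.~Smirnov,
Convergence of Ising interfaces to Schramm's SLE curves. \emph{C. R. Math.} 352 (2014).
\bibitem[CLR23]{CLR} D.~Chelkak, B.~Laslier, M.~Russkikh, Dimer model and holomorphic functions
on t-embeddings of planar graphs. \emph{Proc. Lond. Math. Soc.} 126 (2023).
\bibitem[CS11]{CS11} D.~Chelkak, S.~Smirnov, Discrete complex analysis on isoradial graphs.
\emph{Adv. Math.} 228 (2011).
\bibitem[CS12]{CS12} D.~Chelkak, S.~Smirnov, Universality in the 2D Ising model and conformal
invariance of fermionic observables. \emph{Invent. Math.} 189 (2012).
\bibitem[CW26]{CW} D.~Chelkak, Y.~Wei, Strong RSW estimates for the FK-Ising model on
s-embeddings. arXiv:2610.11990.
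\bibitem[Ga20]{Ga} P.~Galashin, A formula for boundary correlations of the critical Ising
model. arXiv:2010.13345.
\bibitem[GP20]{GP} P.~Galashin, P.~Pylyavskyy, Ising model and the positive orthogonal
Grassmannian. \emph{Duke Math. J.} 169 (2020).
\bibitem[GGT06]{GGT} S.~Gortler, C.~Gotsman, D.~Thurston, Discrete one-forms on meshes and
applications to 3D mesh parameterization. \emph{Comput. Aided Geom. Design} 23 (2006).
\bibitem[JLM01]{JLM} P.~Juutinen, P.~Lindqvist, J.~Manfredi, On the equivalence of viscosity
solutions and weak solutions for a quasi-linear equation. \emph{SIAM J. Math. Anal.} 33 (2001).
\bibitem[KLRR22]{KLRR} R.~Kenyon, W.~Y.~Lam, S.~Ramassamy, M.~Russkikh, Dimers and circle
patterns. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).
\bibitem[KW41]{KW} H.~A.~Kramers, G.~H.~Wannier, Statistics of the two-dimensional ferromagnet.
Part~I. \emph{Phys. Rev.} 60 (1941).
\bibitem[Lis16]{Lis} M.~Lis, The planar Ising model and total positivity. arXiv:1606.06068.
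\bibitem[Ma23]{Ma} R.~Mahfouf, Crossing estimates for the Ising model on general s-embeddings.
Preprint, 2023.
\bibitem[OAI26]{OAI} OpenAI, Quenched SLE universality for weakly disordered FK--Ising
interfaces. Preprint, \texttt{github.com/openai/math}, 2026.
\bibitem[Pa25]{Pa} S.~C.~Park, Conformal invariance of the FK-Ising model on Lorentz-maximal
s-embeddings. arXiv:2512.10142.
\bibitem[Sm10]{Sm} S.~Smirnov, Conformal invariance in random cluster models. I. Holomorphic
fermions in the Ising model. \emph{Ann. of Math.} 172 (2010).
\end{thebibliography}

\end{document}
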